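# Exact reduction of the Painlevé equations to the first Painlevé equation near a turning point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kawai and Takei showed that, near a simple turning point, the Painlevé equations with a small parameter can be reduced by formal series to the first Painlevé equation. An actual transformation is constructed here. It is biholomorphic on a fixed neighbourhood of the turning point in phase space, and it takes every solution exactly to a first Painlevé transcendent, whose Stokes multipliers are cross-ratios of the original monodromy data. The transformation is the Borel sum of a series whose coefficients are analytic at the turning point and are given by Cauchy integrals.

**Keywords.** Painlevé equations, turning point theory, exact WKB analysis, Borel summability

**AMS subject classifications.** 34M55, 34M56, 34M60, 34E20

## 1. Introduction

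We study the Painlevé equations $P_J$ ($J=\mathrm{II},\dots,\mathrm{VI}$) in the Hamiltonian form
$$\hbar\frac{dq}{dt}=\frac{\partial K}{\partial p},\qquad \hbar\frac{dp}{dt}=-\frac{\partial K}{\partial q},\tag{1.1}$$
where $\hbar$ is small and complex. At $\hbar=0$ the Hamiltonian reduces to $H=p^2/W(q,t)+U(q,t)$, with $U$ and $W$ rational. A *simple turning point* is a point $(t_0,q_0,0)$ of phase space at which $U$ and $W$ are regular, $W\neq0$, and
$$U_q=U_{qq}=0,\qquad U_{qqq}\ne0 .$$
Two equilibria of the frozen system merge there. The part played by Airy's equation in the linear theory [22] is expected to be played by
$$\hbar\,\frac{dQ}{dT}=P,\qquad \hbar\,\frac{dP}{dT}=6Q^2+T.\tag{1.2}$$

Kawai and Takei [15] confirmed this at the formal level. They found series in $\hbar$ which transform the linear equation underlying $P_J$ into the one underlying (1.2), and with it the formal power series solution. Their theorem was extended to two-parameter formal solutions [2, 16], to Painlevé hierarchies [18], and to degenerate Stokes segments [10]. These results are identities between formal series, and their analytic interpretation was left open; see the concluding discussion in [17]. As far as we know, no actual transformation valid in a neighbourhood of the turning point has been constructed.

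The rigorous results near the turning point concern double scaling limits, in which $t-t_0$ shrinks with $\hbar$; see [14, 5]. Recent work on Borel summation [1, 4] concerns formal power series solutions, whose coefficients are singular at $t_0$. For linear equations, exact reductions near a multiple turning point are due to Sibuya [23] and Hulek [9]. Kamimoto and Koike [12] proved Borel summability of the reduction to Airy's equation.

We prove that (1.1) is exactly equivalent to (1.2) on a neighbourhood of $(t_0,q_0,0)$ that does not depend on $\hbar$ (Theorem 5.1). One map serves for all solutions, and it is Borel summable in all but countably many directions.

The method comes from Dunster's treatment of inhomogeneous linear equations [6], which builds on [7]. There, exact solutions attached to the various sectors are combined with solutions of a model equation so that the connection coefficients cancel. What remains is analytic at the turning point. It is estimated on a surrounding loop and recovered inside by Cauchy's formula, while the Cauchy–Goursat theorem fixes the unknown constant. We apply this to the linear equation underlying (1.1). The unknown constants are now $T,Q,P$, and since the connection coefficients are first integrals, matching them conjugates the two nonlinear flows. The matching of Stokes multipliers goes back to [23]. Our use of the Cauchy–Pompeiu integral is modelled on the $\bar\partial$ version [20] of the Riemann–Hilbert method.

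Section 2 describes the comparison equation. In section 3 solutions are estimated on an annulus surrounding the turning point, and in section 4 the estimates are carried inside. Section 5 contains the application to (1.1).

## 2. Solutions of the comparison equation

All our linear equations have the form
$$\hbar^2\psi''=F\psi,\qquad F=V(x)-\frac{\hbar p}{x-q}+\frac{3\hbar^2}{4(x-q)^2},\qquad V(q)=p^2,\tag{2.1}$$
with $V$ analytic near $q$. The exponents at $q$ are $-\frac12$ and $\frac32$, and the condition $V(q)=p^2$ says precisely that no logarithm occurs. Put $y=(x-q)^{1/2}\psi$ and $Y=\big(y,\ (\hbar y'-py)/(x-q)\big)^{\mathsf T}$. Then (2.1) becomes
$$\hbar Y'=\begin{pmatrix}p&x-q\\ (V-p^2)/(x-q)&-p\end{pmatrix}Y,\tag{2.2}$$
which is regular at $q$. A *line* is a one-dimensional space of solutions, and we identify the lines of (2.1) and (2.2).

The comparison equation has independent variable $z$, parameters $(q,p)=(Q,P)$, and
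$$V=4z^3+2Tz+E,\qquad E=P^2-4Q^3-2TQ .$$
We denote its potential by $F_I(z;T,Q,P)$. Its system is $\hbar Y'=LY$, and (1.2) is the condition for this to be compatible with $\hbar\,\partial_TY=BY$, where
$$L=\begin{pmatrix}P&z-Q\\4z^2+4Qz+4Q^2+2T&-P\end{pmatrix},\qquad B=\begin{pmatrix}0&\frac12\\2z+4Q&0\end{pmatrix}.\tag{2.3}$$

Let $\vartheta=\arg\hbar$ and $\beta_k=\beta_k(\vartheta)=\frac25(\vartheta+k\pi)$. The following facts are classical [11, 13]. For each $k$ there is a unique solution, entire in $z$ and analytic in the parameters, such that
$$Y_k=\tfrac12e^{(2k-1)\pi i/4}\begin{pmatrix}z^{-1/4}&0\\0&z^{1/4}\end{pmatrix}\left\{\begin{pmatrix}1\\-2(-1)^k\end{pmatrix}+O(z^{-1/2})\right\}e^{-(-1)^k(\frac45z^{5/2}+Tz^{1/2})/\hbar}\tag{2.4}$$
as $z\to\infty$ in closed subsectors of $|\arg z-\beta_k|<\frac35\pi$. We call its span the $k$th *recessive line*. These lines are preserved by the equation $\hbar\,\partial_TY=BY$.

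From (2.4) we have $Y_{k+5}=Y_k$ and $\det(Y_k,Y_{k+1})=1$. Therefore
$$Y_{k-1}+Y_{k+1}=s_kY_k,\qquad s_k=\frac{[k-1,k+1]\,[k+2,k+3]}{[k+1,k+2]\,[k+3,k+4]},\tag{2.5}$$
where $[i,j]=\det(Y_i,Y_j)$. The quotient is a cross-ratio, so it depends only on the lines. We use it to define the *multipliers* of any five cyclically ordered lines in which neighbours are distinct. We also write $\mathbf Y_k=(Y_k,Y_{k+1})$, and $N=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$.

**Lemma 2.1.** *For fixed $\hbar$, two triples $(T,Q,P)$ have the same multipliers if and only if they lie on the same solution of (1.2).*

*Proof.* The multipliers are constant along solutions, and the solutions are meromorphic in $\mathbb C$. It is therefore enough to show that $T$ and the multipliers determine $(Q,P)$.

Suppose $L$ and $\tilde L$ have the same $T$ and the same multipliers. By (2.5) the entire matrix $\tilde{\mathbf Y}_k\mathbf Y_k^{-1}$ does not depend on $k$. By (2.4) it equals $1+O(z^{-1/2})$ conjugated by $\operatorname{diag}(z^{-1/4},z^{1/4})$. Liouville's theorem shows that it is a constant matrix $1+bN$. Then $\tilde L_{11}=P-b(z-Q)$, so $b=0$ and $\tilde L=L$. ∎

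## 3. Solutions bounded away from the turning point

Now let (2.1) depend on $\hbar$ and on a parameter $m\in\mathbb C^d$ near $m_0$. We suppose that $q$ and $p$ are analytic in $m$, with $q(m_0)=x_0$ and $p(m_0)=0$. Write $V_*(x)=V(x,m_0,0)$, and assume the following.

(i) $V$ is analytic near $(x,m_0,0)$ for every $x$ outside a finite set $\Sigma$ not containing $x_0$. The function $V_*$ is rational, and has a zero of order exactly three at $x_0$.

(ii) $V_*\,dx^2$ has at least one pole of order $n\ge2$ on the sphere. At each such finite pole $a$ there is an analytic function $a(m)$, with $a(m_0)=a$, such that $(x-a(m))^nF$ is analytic near $(a,m_0,0)$. If $\infty$ is such a pole, then $x^{4-n}F$ is analytic near $(\infty,m_0,0)$.

Throughout, $o(1)$ refers to the limit $(m,\hbar)\to(m_0,0)$. Other estimates are uniform for $m$ in a neighbourhood $\mathcal M$ of $m_0$ and for small $|\hbar|$. We shrink $\mathcal M$ and the bound on $|\hbar|$ finitely many times without comment. The letters $c,C$ denote positive constants.

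We begin with a Liouville transformation. At $\hbar=0$ it is a case of the versality theorem of Kostov and Lando [19].

**Lemma 3.1.** *There is a map $x(\zeta,m,\hbar)$, analytic near $(m_0,0)$ and conformal in a disc $|\zeta|<r_0$, such that the substitution $\psi=x'^{1/2}\tilde\psi$ gives an equation of the form (2.1) with potential*
$$\tilde F=F_I(\zeta;T^0,Q^0,P^0)+\hbar^2\varrho(\zeta,m,\hbar).\tag{3.1}$$
*Here $\varrho$ is analytic, and $T^0,Q^0,P^0$ are analytic functions of $(m,\hbar)$ which vanish at $(m_0,0)$.*

*Proof.* Define $x_*(\zeta)$ by $\frac45\zeta^{5/2}=\int_{x_0}^{x_*}V_*^{1/2}dx$. One of the five possible branches is fixed once and for all. Choose $r_0$ so that $x_*$ is conformal on a neighbourhood of $|\zeta|\le r_0$.

Let $v=V-\hbar p/(x-q)$. Near the image of the circle $|\zeta|=r_0$, the function $v^{1/2}$ changes sign after one circuit. It has a unique primitive $\xi(x,m,\hbar)$ with the same property.

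Let $\mathcal A$ be the algebra of absolutely convergent Taylor series on $|\zeta|\le r_0$. For $x\in\mathcal A$ near $x_*$, the function $\zeta^{-1/2}\xi(x(\zeta),m,\hbar)$ is single-valued on the circle. The part of its Laurent series with positive powers defines an analytic map into $\zeta\mathcal A$. At $(x_*,m_0,0)$ this map has the value $\frac45\zeta^2$. Its derivative there is $\delta x\mapsto2\zeta\,\delta x/x_*'$, which is an isomorphism. The implicit function theorem therefore gives $x(\zeta,m,\hbar)$ such that
$$\xi(x(\zeta))=\zeta^{1/2}\left(\tfrac45\zeta^2+T^0+\text{negative powers of }\zeta\right).$$

The right side continues the left side to the exterior of the circle. Differentiating and squaring, we see that $vx'^2$ is meromorphic in the plane and equals $4\zeta^3+2T^0\zeta+O(1)$ at infinity. If $Q^0$ is defined by $x(Q^0)=q$, it follows that
$$vx'^2=4\zeta^3+2T^0\zeta+\text{const}-\frac{\hbar p\,x'(Q^0)}{\zeta-Q^0}.$$
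Now $\tilde F=x'^2F-\frac12\hbar^2\{x,\zeta\}$, where the braces denote the Schwarzian derivative. This has the singular part required in (2.1), with
$$P^0=p\,x'(Q^0)-\tfrac34\hbar\,x''(Q^0)/x'(Q^0).\tag{3.2}$$
Its regular part is $4\zeta^3+2T^0\zeta+\text{const}+O(\hbar^2)$. A change of variable introduces no logarithms, so the regular part equals $(P^0)^2$ at $Q^0$. This fixes the constant up to $O(\hbar^2)$ and gives (3.1). Finally we decrease $r_0$ slightly, so that $x$ is conformal. ∎

The next lemma is a form of the Liouville–Green approximation which allows the path to end at a double pole.

**Lemma 3.2.** *Let $\Gamma$ be a piecewise smooth path, oriented from an inner end to an outer end. Let $\phi\neq0$ be analytic along $\Gamma$, and put $l=\int_\Gamma|\phi\,dx|$. Suppose that $0<\eta\le\frac12\kappa\le\frac12$ and that on $\Gamma$*
$$\Re(\phi\,dx/\hbar)\ge\kappa|\phi\,dx/\hbar|,\qquad |F/\phi^2-1|\le\tfrac12\kappa\eta,\qquad|\hbar\phi'/\phi^2|\le\tfrac12\kappa\eta .\tag{3.3}$$
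*For a solution of $\hbar^2\psi''=F\psi$ put $w=1+\hbar\psi'/(\phi\psi)$.*

*(a) If $|w|\le\eta$ at the outer end, then $|w|\le\eta$ on $\Gamma$.*

*(b) Let $w_1,w_2$ be two such functions, for potentials $F_1,F_2$ which both satisfy (3.3). Then at the inner end*
$$|w_1-w_2|\le2\eta\,e^{-\kappa l/(2|\hbar|)}+\frac2\kappa\sup_\Gamma\left|\frac{F_1-F_2}{\phi^2}\right|.$$

*(c) If $l=\infty$, exactly one line satisfies $|w|\le\eta$ on $\Gamma$. It depends analytically on any parameters on which the equation does.*

*Proof.* We have
$$\frac\hbar\phi\,w'=2w-w^2+\Big(\frac F{\phi^2}-1\Big)-\frac{\hbar\phi'}{\phi^2}(w-1).$$
Let $d\sigma=|\phi\,dx|$. Where $|w|=\eta$,
$$|\hbar|\,d|w|/d\sigma\ge2\kappa\eta-\eta^2-\tfrac12\kappa\eta(2+\eta)>0,$$
and this proves (a). Subtracting the equations for $w_1$ and $w_2$ gives
$$|\hbar|\,d|w_1-w_2|/d\sigma\ge\tfrac12\kappa|w_1-w_2|-|F_1-F_2|/|\phi|^2,$$
and integration proves (b). For (c), impose $w=0$ at points tending to the outer end. By (b) the resulting functions converge, uniformly in the parameters, and the limit is unique. ∎

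A path satisfying the first inequality in (3.3) is called *progressive*.

For real $\theta$, five Stokes curves $\Gamma_k$ issue from $x_0$, on which $e^{-i\theta}\int_{x_0}^xV_*^{1/2}dx$ is real. We number them so that $\Gamma_k$ starts as the image under $x_*$ of the ray $\arg\zeta=\beta_k(\theta)$. We call $\theta$ *regular* if each $\Gamma_k$ ends at a pole of order at least two, without meeting $\Sigma$ or a zero of $V_*$ on the way.

All but countably many $\theta$ are regular. Indeed, only countably many directions contain a trajectory of finite length joining two points of the finite set formed by $\Sigma$, $\infty$ and the zeros of $V_*$. In the other directions every trajectory leaving a zero ends at a pole of order at least two [24, §§10–11].

For regular $\theta$, let $\ell_k$ be the line that is recessive at the end of $\Gamma_k$, continued back along $\Gamma_k$. It is spanned by a subdominant solution at an irregular singularity, and by a Frobenius solution at a regular one.

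Let $\phi_k$ be the branch of $2\zeta^{3/2}$ for which $\zeta\phi_k/\hbar>0$ on $\arg\zeta=\beta_k$. Let $\Theta$ be a compact interval. Consider five lines of the equation with potential (3.1), analytic in $(m,\hbar)$ for $\arg\hbar$ near $\Theta$. We call them *admissible on $\Theta$* if there are fixed points $\zeta_k^*$ such that
$$0<|\zeta_k^*|<r_0,\qquad|\arg\zeta_k^*-\beta_k(\vartheta)|<\tfrac15\pi\quad(\vartheta\in\Theta),\qquad\frac{\hbar\tilde\psi_k'}{\tilde\psi_k}=-\phi_k+o(1)\ \text{ at }\zeta_k^*.\tag{3.4}$$
Every interval of length less than $\pi$ has an admissible family, obtained by prescribing Cauchy data at suitable points $\zeta_k^*$.

**Lemma 3.3.** *Let $\theta$ be regular. For some $\epsilon>0$ the lines $\ell_k$, continued analytically in $\hbar$, are admissible on both $[\theta-\frac12\pi-\epsilon,\theta+\epsilon]$ and $[\theta-\epsilon,\theta+\frac12\pi+\epsilon]$. For each such $\hbar$ they are recessive lines at poles.*

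*Proof.* First let $\arg\hbar$ lie in a compact subset of $(\theta-\frac12\pi,\theta+\frac12\pi)$. Apply Lemma 3.2 to the part of $\Gamma_k$ beyond a point near $x_0$, with $\phi=V_*^{1/2}$. If the curve ends at a finite pole, first translate $x$ by $a(m)-a$. The path is progressive and has infinite length. By (i) and (ii), $F/\phi^2-1$ and $\hbar\phi'/\phi^2$ are $o(1)$ uniformly on it.

Part (c) gives a line with $w=o(1)$. This line is recessive, so it is $\ell_k$. By adding a short progressive segment at the inner end, we get $w=o(1)$ uniformly near any given point of $\Gamma_k$. This gives (3.4), with $\zeta_k^*$ on the ray $\arg\zeta=\beta_k(\theta)$.

Next, by the local structure of trajectories at a pole [24, §7], the inverse of $\xi=\int_{x_0}^x\phi\,dx$ continues from the ray $\arg\xi=\theta$ to a sector $|\arg\xi-\theta|<4\epsilon$. There it avoids $\Sigma$ and the zeros of $V_*$, and tends to the same pole. Hence $\theta\pm2\epsilon$ are regular.

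If $|\arg\hbar-\theta|\le\epsilon$, each point of the new Stokes curves can be joined to $\Gamma_k$ by a progressive segment in this sector. By (a) and (c) the new curves define the same lines. The first part of the proof, applied to $\theta\pm2\epsilon$, now gives the result. ∎

A superscript $0$ will indicate the comparison equation with parameters $(T^0,Q^0,P^0)$. Fix $\vartheta_0\in\Theta$, take $\beta_k=\beta_k(\vartheta_0)$, and put
$$\Omega_k=\{r\le|\zeta|\le4r,\ |\arg\zeta-\beta_k|\le\tfrac12\pi\}.$$

**Lemma 3.4.** *Let five lines be admissible on $\Theta$, let $r$ be small, and let $\arg\hbar$ be near $\vartheta_0$. The lines have generators $Y_k=Y_{k+5}$, analytic in $(m,\hbar)$, such that $\det\mathbf Y_k=1$ and*
$$J_k:=\mathbf Y_k^0\mathbf Y_k^{-1}=1+O(\hbar)\quad\text{on }\Omega_k\cap\Omega_{k+1}.\tag{3.5}$$
*For two admissible families, the matrices $J_k$ differ by $O(e^{-c/|\hbar|})$.*

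*Proof.* Use the variable $\xi=(-1)^k\frac45e^{-i\vartheta_0}\zeta^{5/2}$. Then $\Omega_k$ becomes the set $\rho\le|\xi|\le32\rho$, $|\arg\xi|\le\frac54\pi$, where $\rho=\frac45r^{5/2}$. The point $\zeta_k^*$ lies in the right half-plane. For small $r$ it can be joined by a segment to $\xi=64\rho$, with $\Re\xi$ decreasing.

From $64\rho$ we reach any point of $\Omega_k$ with $|\arg\xi|\le\frac34\pi$ by one segment. We reach the other points by two segments, which meet at $\frac12\rho e^{\pm3\pi i/4}$. These paths stay away from $0$ and have length at least $32\rho$. Traversed backwards, they are uniformly progressive for $\phi_k$. The other conditions in (3.3) hold on them once $\mathcal M$ and $|\hbar|$ are small.

The same paths serve for the comparison equation, preceded by the ray from $+\infty$ to $64\rho$. Let $S_k=\hbar\tilde\psi_k'/\tilde\psi_k$. Lemma 3.2 and (3.1) give
$$S_k=-\phi_k+o(1),\qquad S_k-S_k^0=O(\hbar^2)\qquad\text{on }\Omega_k .$$

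Write $Y_k=y_k\,(1,v_k)^{\mathsf T}$, and normalize by $y_k=y_k^0$ at $\zeta=re^{i\beta_k}$. Then on $\Omega_k$
$$\frac{y_k}{y_k^0}=\exp\Big(\frac1\hbar\int(S_k-S_k^0)\,d\zeta\Big)=1+O(\hbar),\qquad v_k-v_k^0=\frac{S_k-S_k^0}{\zeta-Q^0}=O(\hbar^2).$$
On $\Omega_k\cap\Omega_{k+1}$ the functions $v_k$ and $v_{k+1}$ are bounded, and their difference is bounded away from zero. This gives (3.5), and in particular $d_k=\det\mathbf Y_k=1+O(\hbar)$. Multiplying $Y_k$ by
$$\big(d_{k+1}d_{k+3}/(d_kd_{k+2}d_{k+4})\big)^{1/2}$$
makes all five determinants equal to one and preserves (3.5).

For two admissible families the potentials coincide. Lemma 3.2(b) shows that their functions $S_k$ differ by $O(e^{-c/|\hbar|})$. Each subsequent step preserves this estimate, after decreasing $c$. ∎

## 4. Solutions close to the turning point

Our result for the linear equation is as follows.

**Theorem 4.1.** *Assume (i) and (ii), and let $\theta$ be regular. There are a disc $D$ about $x_0$, a neighbourhood $\mathcal M$ of $m_0$, and a sector*
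$$\mathcal S=\{0<|\hbar|<\hbar_0,\ |\arg\hbar-\theta|<\tfrac12\pi+\epsilon\},$$
*together with analytic functions $z$ on $D\times\mathcal M\times\mathcal S$ and $T,Q,P$ on $\mathcal M\times\mathcal S$, having the following properties.*

*(a) The map $x\mapsto z$ is conformal, and*
$$F=z'^2F_I(z;T,Q,P)-\tfrac12\hbar^2\{z,x\},\qquad Q=z(q),\qquad P=\frac p{z'(q)}+\frac{3\hbar z''(q)}{4z'(q)^2}.\tag{4.1}$$

*(b) The substitution $\psi=z'^{-1/2}\psi_I(z)$ takes the $k$th recessive line of the comparison equation to $\ell_k$. Hence the multipliers of $(T,Q,P)$ are those of the lines $\ell_k$.*

*(c) There are functions $z_j$, analytic in $D\times\mathcal M$, and a constant $A$, such that for all $n\ge 1$*
$$\Big|z-\sum_{j<n}z_j\hbar^j\Big|\le CA^nn!\,|\hbar|^n\quad\text{on }D\times\mathcal M\times\mathcal S .\tag{4.2}$$
*The same holds for $T$, $Q$ and $P$. The series do not depend on $\theta$, and the four functions are their Borel sums in the direction $\theta$.*

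We first match the multipliers by a linear transformation of the system.

**Proposition 4.2.** *Let five lines be admissible on $\Theta$. There are unique analytic functions $Q^1,P^1$, and a unique unimodular matrix $G$ analytic in a fixed disc about $\zeta=0$, with the following properties. First,*
$$(Q^1,P^1,G)=(Q^0,P^0,1)+O(\hbar).$$
*Second, $Y\mapsto GY$ takes the system belonging to (3.1) to the comparison system with parameters $(T^0,Q^1,P^1)$, and takes the five lines to its recessive lines.*

*For two admissible families, the triples $(Q^1,P^1,G)$ differ by $O(e^{-c/|\hbar|})$.*

*Proof.* Lemma 2.1 gives the uniqueness of $Q^1$ and $P^1$. At least three of the five lines are distinct, so $G$ is unique up to sign, and the estimate fixes the sign. By uniqueness and compactness, we may therefore restrict $\arg\hbar$ to a neighbourhood of one value $\vartheta_0$.

Take $r$ and $Y_k$ from Lemma 3.4. Cover the plane by the disc $D_\circ=\{|\zeta|<4r\}$ and the five sets
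$$D_k=\{|\zeta|>2r,\ \beta_k-\tfrac1{10}\pi<\arg\zeta<\beta_{k+1}+\tfrac1{10}\pi\}.$$
On these sets define, respectively,
$$M_\circ=\mathbf Y_0,\qquad M_k=\mathbf Y_k^0\,\mathbf Y_k^{-1}\mathbf Y_0 .$$
The product $\mathbf Y_k^{-1}\mathbf Y_0$ is constant, so $M_k$ is an entire solution of the comparison system. Also $M_kM_\circ^{-1}=J_k$.

Let $s_k$ be the multipliers of the given lines. By (2.5), the matrix $M_kM_{k-1}^{-1}$ fixes $Y_k^0$ and adds $(s_k-s_k^0)Y_k^0$ to $Y_{k-1}^0$. Therefore
$$\|M_kM_{k-1}^{-1}-1\|=|s_k-s_k^0|\,|Y_k^0|^2.$$
On the arc $|\zeta|=r$, $|\arg\zeta-\beta_k|\le\frac1{10}\pi$, this quantity is bounded, because there $M_kM_{k-1}^{-1}=J_kJ_{k-1}^{-1}$. The rays leading outwards from the arc are progressive, so $S_k^0=-\phi_k(1+o(1))$ on them by Lemma 3.2(c). Integrating along these rays gives
$$M_kM_{k-1}^{-1}=1+O\big(e^{-c|\zeta|^{5/2}/|\hbar|}\big)\quad\text{on }D_{k-1}\cap D_k.\tag{4.3}$$

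Choose a smooth partition of unity $\chi_j$ subordinate to the six sets, with bounded derivatives and independent of $(m,\hbar)$. Put $M=\sum\chi_jM_j$. By (3.5) and (4.3), $MM_j^{-1}=1+O(\hbar e^{-|\zeta|})$ on $D_j$, and
$$\omega:=(\bar\partial M)M^{-1}=O(\hbar e^{-|\zeta|}).$$
Consequently the equation
$$R(\zeta)=1+\frac1\pi\iint\frac{R(s)\,\omega(s)}{s-\zeta}\,dA(s)\tag{4.4}$$
can be solved by a Neumann series in the supremum norm. The solution is analytic in $(m,\hbar)$, and $R=1+O(\hbar)$. At infinity it has an expansion
$$R\sim1+R_1\zeta^{-1}+R_2\zeta^{-2}+\cdots,$$
whose coefficients are moments of $R\omega$ and are $O(\hbar)$.

Since $\bar\partial R=-R\omega$, the matrix $\Psi=RM$ is entire. The matrix $X_k=\Psi M_k^{-1}$ is analytic in $D_k$ and has the same expansion as $R$. This expansion may be differentiated in closed subsectors. Liouville's theorem gives $\det\Psi=1$, and shows that
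$$\hbar\Psi'\Psi^{-1}=X_kL^0X_k^{-1}+\hbar X_k'X_k^{-1}$$
is a traceless polynomial. Its coefficients are polynomials in $R_1,R_2$ and the parameters.

Put $b=(R_1)_{12}$. The entries of this polynomial in positions $11$, $12$ and $21$ are $4b\zeta+O(1)$, $\zeta+O(1)$ and $4\zeta^2+O(\zeta)$. Conjugation by $1+4bN$ makes the first entry constant. We define $P^1$ and $Q^1$ by writing the first row of the conjugated matrix as $(P^1,\ \zeta-Q^1)$.

Since $X_k^{-1}X_k'=O(\zeta^{-2})$, the determinant of this matrix is
$$\det L^0+O(1)=-4\zeta^3-2T^0\zeta+O(1).$$
This determines the remaining entry, and shows that the matrix is $L(\zeta;T^0,Q^1,P^1)$.

Set $G=(1+4bN)\Psi\mathbf Y_0^{-1}$, which equals $(1+4bN)R$ for $|\zeta|<2r$. It has the required estimate and transforms the system as stated. Moreover $GY_k$ continues to the entire solution $(1+4bN)X_kY_k^0$, which is recessive on the $k$th ray.

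Finally, for two admissible families, Lemma 3.4 and (4.3) show that the matrices $\omega$ differ by $O(e^{-c/|\hbar|}e^{-|\zeta|})$. The last assertion follows from (4.4). ∎

*Proof of Theorem 4.1.* We first replace $G$ by a change of variable. This step works for any admissible family.

Let $\Pi(\zeta,a,\tau)$ be the matrix that transports simultaneous solutions of the two systems with matrices (2.3) from $(\zeta,T^0)$ to $(\zeta+\hbar a,\,T^0+\hbar\tau)$. Here $(Q,P)$ evolves by (1.2) from the initial value $(Q^1,P^1)$. Written in the variables $a$ and $\tau$, all these differential equations are regular at $\hbar=0$. Hence $\Pi$ is analytic in all its arguments, and
$$\Pi=1+aL+\tau B+O\big((|a|+|\tau|)^2\big).$$

We seek a bounded analytic function $a(\zeta)$ on a fixed disc, and a number $\tau$, such that
$$\big(\Pi(\zeta,a(\zeta),\tau)\,G(\zeta)\big)_{12}=0.\tag{4.5}$$
When $G=1$ a solution is $a=\tau=0$. When the parameters also vanish, the derivative of (4.5) is $(a,\tau)\mapsto\zeta a(\zeta)+\frac12\tau$, which is an isomorphism. The implicit function theorem gives $(a,\tau)$ as an analytic function of $(G,T^0,Q^1,P^1,\hbar)$, and $(a,\tau)=O(\hbar)$.

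Define $z=\zeta+\hbar a(\zeta)$ and $T=T^0+\hbar\tau$, and let $(Q,P)$ be the evolved values at $T$. By (4.5), the first component of each solution $Y(\zeta)$ agrees with that of the corresponding comparison solution at $(z(\zeta),T)$, up to a common nonvanishing factor. Ratios of solutions therefore correspond under $\zeta\mapsto z$.

Taking Schwarzian derivatives, and composing with the map of Lemma 3.1, gives the first identity in (4.1). The other two follow on comparing singular parts, as in (3.2). The evolution in $T$ preserves the recessive lines, so the five given lines correspond to them.

Now apply this to the lines $\ell_k$ on the two intervals of Lemma 3.3. By uniqueness the two results agree on the overlap. This proves (a) and (b).

For (c), cover the remaining directions by intervals on which admissible families are defined by Cauchy data. Increasing $\vartheta$ by $2\pi$ only renumbers the lines. We obtain bounded analytic functions $(z,T,Q,P)$ on finitely many sectors which cover a punctured disc in the $\hbar$ plane. By Proposition 4.2 and the analyticity of the implicit function, they differ by $O(e^{-c/|\hbar|})$ on the overlaps.

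The Ramis–Sibuya theorem [3] states that such functions, with values in a Banach space, have a common expansion satisfying (4.2) on closed subsectors. We decrease $\epsilon$ and $\hbar_0$ accordingly. Two regular directions can be included in the same cover, so the series do not depend on $\theta$. Since $\mathcal S$ has opening greater than $\pi$, Watson's theorem [3] identifies the functions with the Borel sums. ∎

### 4.1. Computation of the coefficients

The leading terms are those of Lemma 3.1 at $\hbar=0$. Thus
$$V(x,m,0)=(4z_0^3+2T_0z_0+E_0)\,z_0'^2,\qquad Q_0=z_0(q),\qquad P_0=p/z_0'(q).\tag{4.6}$$
The functions $z_0$ and $T_0$ depend on $m$ only through the function $V(\cdot,m,0)$.

For the later terms, use $\zeta=z_0$ as variable and put $\mu=(4\zeta^3+2T_0\zeta+E_0)^{1/2}$. On a loop surrounding $Q_0$ and the zeros of $\mu$, form the two formal solutions $S_\pm$ of $\hbar S'+S^2=F$. By (4.1), the differential $(S_+-S_-)\,dx$ is the pull-back of the corresponding differential for the comparison equation. So the same is true of the primitives that change sign after one circuit.

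Regard $E$ as a separate unknown. Then $Q$ and $P$ occur only in terms containing a factor $\hbar$. Equating coefficients of $\hbar^j$ gives
$$\mu z_j+T_j\int\frac{\zeta\,d\zeta}\mu+\frac{E_j}2\int\frac{d\zeta}\mu=\Lambda_j,$$
where $\Lambda_j$ is known from the earlier terms.

After division by $\mu$, the two integrals are analytic outside the loop. They equal $\frac12\zeta^{-1}+O(\zeta^{-3})$ and $-\frac12\zeta^{-2}+O(\zeta^{-4})$ respectively. By Theorem 4.1, $z_j$ is analytic inside the loop. As in [6], the Cauchy–Goursat theorem now supplies the constants, and Cauchy's formula supplies the function:
$$T_j=\frac1{\pi i}\oint\frac{\Lambda_j}{\mu}\,d\zeta,\qquad E_j=-\frac2{\pi i}\oint\frac{\zeta\Lambda_j}{\mu}\,d\zeta,\qquad z_j(\zeta)=\frac1{2\pi i}\oint\frac{\Lambda_j(s)\,ds}{\mu(s)(s-\zeta)}.$$
Then $Q_j$ and $P_j$ follow from (4.1).

## 5. The Painlevé equations

Each system (1.1) governs the isomonodromic deformations of an equation (2.1), with $m=(t,q,p)$; see [21] and [17, Chap. 4]. We use two facts about these equations.

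First, $V$ is rational in $x$, and
$$V(x,m,0)=W(x,t)\{H(t,q,p)-U(x,t)\}.\tag{5.1}$$
For example, $W=2$ and $U=-\frac12(x^4+tx^2+2\alpha x)$ for $P_{\mathrm{II}}$, while for $P_{\mathrm{VI}}$
$$W=\frac{t(t-1)}{x(x-1)(x-t)},\qquad-WU=\frac{\alpha_0}{x^2}+\frac{\alpha_1}{(x-1)^2}+\frac{\alpha_\infty}{x(x-1)}+\frac{\alpha_t}{(x-t)^2}.$$

Second, the monodromy data, including the Stokes and connection matrices, are constant along solutions of (1.1) [8, 11, 21]. In particular the multipliers of the lines $\ell_k$ are constant.

Let $m_0=(t_0,q_0,0)$ be a simple turning point, with $t_0$ not a fixed singularity of $P_J$. By (5.1), $V_*$ has a triple zero at $q_0$, so (i) holds. We assume that the poles of $F\,dx^2$ of order at least two, other than $x=q$, keep their orders at $(m_0,0)$. This only requires the constants in their leading coefficients to be nonzero, and it gives (ii).

**Theorem 5.1.** *Let $\theta$ be regular, and let $\Phi_\hbar=(T,Q,P)$ be given by Theorem 4.1. After $\mathcal M$ and $\hbar_0$ are decreased, the following hold for all $\hbar\in\mathcal S$.*

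*(a) The map $\Phi_\hbar$ is biholomorphic from $\mathcal M$ onto a domain containing a fixed ball about the origin. Both $\Phi_\hbar$ and, on this ball, its inverse are Borel sums of series with analytic coefficients, with remainder bounds of the form (4.2).*

*(b) It maps the solution curves of (1.1) exactly onto those of (1.2). Along them*
$$\frac{dT}{dt}=\frac{2z_0'(q)^2}{W(q,t)}+O(\hbar).\tag{5.2}$$

*(c) Let $(q(t),p(t))$ be any solution of (1.1) that meets $\mathcal M$, continued meromorphically over a fixed small disc about $t_0$. There is one solution $y$ of $y''=6y^2+s$ such that*
$$(t,q,p)=\Phi_\hbar^{-1}\Big(T,\ \hbar^{2/5}y(\hbar^{-4/5}T),\ \hbar^{3/5}y'(\hbar^{-4/5}T)\Big)\tag{5.3}$$
*whenever $(t,q,p)\in\mathcal M$, however often the solution leaves $\mathcal M$ and returns. The Stokes multipliers of $y$ are the cross-ratios (2.5) of the lines $\ell_k$.*

*Proof.* Consider two points of one solution which both lie in $\mathcal M$. Join their values of $t$ by a path in the disc which avoids the discrete set where $(q,p)$ is singular or $q$ meets a pole of $V$. The multipliers of the lines $\ell_k$ are constant along this path. By Theorem 4.1(b) and Lemma 2.1, the images of the two points lie on the same solution of (1.2). After rescaling, this gives (c), once $\Phi_\hbar$ is known to be invertible.

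Write the vector field of (1.1) as
$$X=\hbar\partial_t+K_p\partial_q-K_q\partial_p=X_0+\hbar X_1+\cdots .$$
We have just shown that $\hbar\,XQ=P\,XT$. By (5.1), $z_0$ and $T_0$ depend on $m$ only through $t$ and $H$. Therefore $X_0T_0=0$ and $X_0Q_0=2p\,z_0'(q)/W(q,t)$. Equating coefficients of $\hbar$, and using $P_0=p/z_0'(q)$, we obtain
$$X_1T_0+X_0T_1=2z_0'(q)^2/W(q,t).$$
This proves (5.2).

At $m_0$ we have $H_q=H_p=0$. Thus $X_0$ vanishes there, as do the derivatives of $z_0$ and $T_0$ with respect to the parameters $q$ and $p$. The last identity then gives $\partial_tT_0\ne0$. By (4.6), the Jacobian matrix of $(T_0,Q_0,P_0)$ at $m_0$ is triangular, with diagonal entries $\partial_tT_0$, $z_0'(q_0)$ and $1/z_0'(q_0)$. It is therefore invertible.

On every sector of the cover used in the proof of Theorem 4.1, the map equals $(T_0,Q_0,P_0)+O(\hbar)$. It is thus biholomorphic on a fixed neighbourhood, and the inverses differ by $O(e^{-c/|\hbar|})$ on the overlaps. The Ramis–Sibuya and Watson theorems now give (a).

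Finally, a biholomorphic map which takes each solution curve into a solution curve identifies the two foliations. This completes the proof of (b). ∎

**Remark 1.** Substituting a formal power series solution of (1.1) into the series for $z$ and $T$ gives the relations (4.1), which have the form found in [15]. The coefficients of that formal solution are singular at $t_0$, but those of $\Phi_\hbar$ are not. Truncating the series for $\Phi_\hbar^{-1}$ at its least term gives an error $O(e^{-c/|\hbar|})$ in (5.3), uniformly on the fixed ball.

**Remark 2.** The regular directions are dense, and $\mathcal S$ has opening greater than $\pi$. An exact conjugacy with the same asymptotic expansion therefore exists for every value of $\arg\hbar$. We do not claim Borel summability in the non-regular directions, and we do not treat turning points with $U_{qqq}=0$.

**Remark 3.** Theorem 4.1 does not restrict $d$, and further apparent singularities may be included in $\Sigma$. So the first paragraph of the proof above applies to any isomonodromic family satisfying (i) and (ii), such as a Garnier system. It shows that $\Phi_\hbar$ maps every solution curve in $\mathcal M$ into a solution curve of (1.2).

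### 5.1. The second Painlevé equation

For $\hbar^2q''=2q^3+tq+\alpha$ with $\alpha\ne0$, the turning points are given by $4q_0^3=\alpha$ and $t_0=-6q_0^2$. They are all simple, and
$$V_*=(x-q_0)^3(x+3q_0),\qquad z_0'(q_0)^5=q_0 .$$

Since $V_*$ is a polynomial, a direction can fail to be regular only if a Stokes curve joins $q_0$ to $-3q_0$. At infinity $V_*^{1/2}=x^2+\frac12t_0+\alpha/x+\cdots$, so the integral of $V_*^{1/2}$ along such a curve is $\pm\pi i\alpha$. Hence $\theta$ is regular whenever $\Re(\alpha e^{-i\theta})\neq0$. For real $\alpha$ this includes the direction of positive $\hbar$.

The five curves $\Gamma_k$ then end in five different sectors out of the six at infinity, because two of them cannot bound a region containing no pole. The rule for finding the transcendent in (5.3) is therefore simple. Of the six subdominant solutions of (2.1), discard the one whose sector is not reached, and form the cross-ratios (2.5) of the other five.

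In particular, $s_k=0$ exactly when $\ell_{k-1}=\ell_{k+1}$. The solutions of $P_{\mathrm{II}}$ having such a coincidence are carried exactly to Boutroux's truncated solutions of the first Painlevé equation [13].
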